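# Positive solutions of $Lu=\alpha u^p$ in rough domains: classification, polar sets and the compact support property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dynkin and Kuznetsov asked whether every positive solution of $\Delta u=u^p$ is σ-moderate, and hence determined by its fine boundary trace. This is known in $C^2$ domains. We prove it for every $p>1$ in all bounded Lipschitz and NTA domains and in all simply connected planar domains. More generally, we prove it for $Lu=\alpha u^p$, where $L$ is a weakly coercive, possibly non-symmetric operator on a Gromov hyperbolic manifold. In the same generality we characterize the removable (polar) boundary sets, and we derive a necessary and sufficient condition for the compact support property of superdiffusions. Finally, we show that for general planar domains the answer to the Dynkin–Kuznetsov question is negative.

## 1. Introduction

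### 1.1. Previous results

When does a superdiffusion reach the boundary of its state space, or a given part of that boundary? Engländer and Pinsky [EP99] showed that the compact support property is equivalent to uniqueness for a semilinear Cauchy problem. Pinsky [P] studied how the motion and the branching affect this property, and related it to the hitting of points. His two open questions were answered in [EP06]. These papers give sufficient conditions in each direction, and thresholds for model families.

A complete answer requires a description of all positive solutions of

$$Lu=\alpha u^p,\qquad p>1, \tag{1}$$

in terms of the linear operator $L$. A solution is *moderate* if it lies below an $L$-harmonic function. It is *σ-moderate* if it is an increasing limit of moderate solutions. Dynkin and Kuznetsov [DK98] introduced a fine boundary trace that classifies the σ-moderate solutions, and asked whether all solutions are σ-moderate.

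For $\Delta u=u^p$ in a bounded **smooth** domain the theory is complete.

- Removable boundary sets were characterized by Le Gall [LG95], Dynkin–Kuznetsov [DK96] and Marcus–Véron [MV98b].
- All solutions are σ-moderate. This is due to Marcus–Véron [MV98a] for subcritical $p$, Mselati [Ms] for $p=2$, Dynkin [D04] for $p\le2$, and Marcus [Ma] for all $p$ in $C^2$ domains.

In **Lipschitz** domains both problems remained open. Marcus and Véron treated the subcritical case, assuming tangent cones [MV11], and characterized removable sets in polyhedra [MV16]. Ancona and Marcus [AM] described the moderate solutions and the sets that are removable *for moderate solutions*. They presented their work as a first step towards extending [Ma] to Lipschitz domains. As [MV16] points out, it does not give full removability.

### 1.2. Setting

Let $M$ be a complete, connected, noncompact Riemannian manifold of dimension $d\ge2$, with distance $\rho$ and volume $m$. We assume the following.

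- **(H1)** Balls of a fixed radius have smooth, uniformly bi-Lipschitz charts in which $L=\sum a_{ij}\partial_{ij}+\sum b_i\partial_i+c$ is uniformly elliptic. The coefficients $a,b,c$ are uniformly bounded in $C^2,C^1,C^0$ respectively, and are locally in the corresponding Hölder classes.
- **(H2)** There are $\lambda>0$ and a function $\psi>0$ with $(L+3\lambda)\psi\le0$.
- **(H3)** $(M,\rho)$ is Gromov hyperbolic. Its Gromov boundary is denoted $\partial M$.
- **(H4)** $\alpha>0$ is locally Hölder continuous, and $\alpha(x)\le C\alpha(y)$ whenever $\rho(x,y)\le1$.

**Examples.** For a domain $D\subsetneq\mathbb R^d$, let $\delta$ be a regularized distance to $\partial D$. Take $M=D$ with the metric $|dx|/\delta$, and put $L=\delta^2\Delta$, $\alpha=\delta^2$. Then (1) is $\Delta u=u^p$, and (H1) and (H4) hold. Condition (H2) is Hardy's inequality. Both (H2) and (H3) hold in bounded NTA domains, including bounded Lipschitz domains, and in simply connected planar domains [A86, BHK]. One may add a potential $\mu/\operatorname{dist}(\cdot,\partial D)^2$ with $\mu$ below the Hardy constant.

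In a bounded Lipschitz domain, $\Delta$ may be replaced by a uniformly elliptic diffusion generator with coefficients smooth up to the boundary. To check (H2), note that by the exterior cone condition the diffusion from $x$ spends mean time at most $Cr^2\min(1,\delta(x)/r)^{\sigma_0}$ in $\{r/2<\delta\le r\}$, for some $\sigma_0>0$. So for $0<\sigma<\sigma_0$ the Green potential $\psi$ of $\delta^{\sigma-2}$ is $O(\delta^\sigma)$, as required.

The Laplacian on the universal cover of a closed negatively curved manifold is another example.

**Notation.** Solutions are nonnegative and classical, and "harmonic" means $L$-harmonic. Let $G$ be the Green function of $L$, and let $K(x,\xi)$, $\xi\in\partial M$, be the Martin kernel normalized at a base point $o$. Write $K\nu=\int K(\cdot,\xi)\,\nu(d\xi)$.

The least harmonic majorant of a moderate solution $v$ has the form $K\mu$. We call $\mu=\operatorname{tr}v$ its trace. The *fine trace* $(\Gamma_u,\mu_u)$ of a positive solution $u$ is defined as follows.

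- $\Gamma_u$ is the set of $\xi$ such that $K(\cdot,\xi)$ has no positive $(L-\alpha u^{p-1})$-harmonic minorant. Equivalently, $\int\alpha u^{p-1}(Y_t)\,dt=\infty$ almost surely for the diffusion $Y$ conditioned to converge to $\xi$.
- $\mu_u$ is the supremum of the traces of those moderate solutions $v\le u$ whose trace does not charge $\Gamma_u$.

### 1.3. Results

**Theorem 1.** *Assume (H1)–(H4) and $p>1$. Every solution of (1) is σ-moderate. Two positive solutions satisfy $u_1\le u_2$ if and only if $\Gamma_{u_1}\subset\Gamma_{u_2}$ and $\mu_{u_1}\le\mu_{u_2}$ off $\Gamma_{u_2}$. In particular, a solution is determined by its fine trace.*

For a closed set $F\subset\partial M$, say that $u$ *vanishes off $F$* if $u=O(G(\cdot,o))$ near each point of $\partial M\setminus F$. Let $U_F$ be the supremum of all such solutions. For a finite measure $\nu$ on $\partial M$ put

$$\mathcal E_o(\nu)=\int_M G(o,y)\min\{\alpha (K\nu)^p,\;K\nu\}(y)\,dm(y).$$

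**Theorem 2.** *Assume (H1)–(H4). There is a positive solution vanishing off $F$ if and only if $F$ carries a measure $\nu\ne0$ with $\mathcal E_o(\nu)<\infty$. Moreover, for a suitable constant $\varepsilon_0>0$, uniformly in $F$ and $o$,*

$$U_F(o)\asymp\sup\{\nu(F):\ \nu\text{ is carried by }F,\ \ \mathcal E_o(\nu)\le\varepsilon_0\,\nu(F)\}.$$

In NTA domains the criterion can be written in terms of harmonic measure alone.

**Theorem 3.** *Let $D\subset\mathbb R^d$ be a bounded NTA domain, with Green function $G_D$ and harmonic measure $\omega$ at $o$. For $p>1$ and compact $F\subset\partial D$, the following are equivalent.*

1. *$F$ is not removable: $\Delta u=u^p$ has a positive solution tending to $0$ at every point of $\partial D\setminus F$.*
2. *$F$ carries a measure $\nu\neq0$ with $\int_D G_D(o,y)\,K\nu(y)^p\,dy<\infty$.*
3. *$F$ carries a measure $\nu\ne0$ with*
$$\int_F\int_0^1\Big(\frac{\nu(B(\xi,r))}{\omega(B(\xi,r))}\Big)^{p-1}r\,dr\,\nu(d\xi)<\infty .$$

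*In particular, a point $\xi$ is removable if and only if $\int_0^1\omega(B(\xi,r))^{1-p}\,r\,dr=\infty$.*

For $p\le2$, the range of the corresponding super-Brownian motion in $D$, started from unit mass at $x$, meets $F$ with probability $1-e^{-U_F(x)}$ [D02]. So Theorems 2 and 3 estimate hitting probabilities and identify the polar boundary sets.

Now let $X$ be the superdiffusion of [P] on a domain $D\subseteq\mathbb R^d$. It is associated with

$$u_t=\mathcal Au+\beta u-\alpha u^p,\qquad 1<p\le 2, \tag{2}$$

where $\mathcal A$ is a diffusion generator and $\beta$ is bounded above. It has the *compact support property* if, for compactly supported initial measures, $\bigcup_{s\le t}\operatorname{supp}X_s$ is almost surely relatively compact in $D$ for every $t$.

**Theorem 4.** *Suppose that, for some metric on $D$ and some locally Hölder $\tau>0$, the operator $L=\tau(\mathcal A+\beta)$ and the weight $\tau\alpha$ satisfy (H1)–(H4). Let $\mathcal G$ be the Green function of $\mathcal A+\beta$. Suppose that the conditioned diffusions have finite mean lifetime, that is, $\int\mathcal G(o,y)K(y,\xi)\,dy<\infty$ for every $\xi$. This is automatic if $\tau\le Ce^{-c\rho(o,\cdot)}$.*

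*Then the compact support property fails if and only if there is $h>0$ with $(\mathcal A+\beta)h=0$ and*

$$\int_D\mathcal G(o,y)\min\{\alpha h^p,\;h/\tau\}(y)\,dy<\infty .$$

With $\tau=\delta^2$ and $\beta=0$, this applies to the diffusions above in every bounded Lipschitz domain, for every $\alpha$ satisfying (H4).

It also applies on $\mathbb R^d$, $d\ge3$, to $\mathcal A=(1+|x|)^k\Delta$ with $k>2$ and $\beta=0$. Here the metric is $|dx|/\sqrt{1+|x|^2}$ and $h$ is constant. For $\alpha$ satisfying (H4), the compact support property then holds exactly when $\int\alpha(x)(1+|x|)^{2-d-k}dx=\infty$. Proposition 1 of [P] treats the weight $\alpha=(1+|x|)^{k-2}$. Theorem 4 does not cover Theorem 1 of [P], where the conditioned diffusions have infinite lifetime.

Finally, hyperbolicity cannot be dropped.

**Theorem 5.** *Let $1<p\le2$. There is a bounded domain $D\subset\mathbb R^2$ satisfying Hardy's inequality, with $0\in\partial D$, in which $\Delta u=u^p$ has a positive solution vanishing on $\partial D\setminus\{0\}$, but no such solution is moderate. In particular, $D$ carries a solution that is not σ-moderate.*

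### 1.4. Method

Following Marcus [Ma], we regard a solution $u$ as a harmonic function of $L-V$, where $V=\alpha u^{p-1}$, and use Ancona's theory to write $u=K_V\nu$. The new ingredient is a linear inequality, Proposition 8, which compares $K$ with $K_V$ for every bounded potential $V\ge0$. Its integrand is convex and homogeneous, so it suffices to prove it for Dirac masses. It replaces the Bessel capacity estimates of the smooth theory.

## 2. Preliminaries

In Sections 2–4, constants implicit in $\lesssim$ and $\asymp$ depend only on $p$, the constants in (H1)–(H4), and upper bounds for the potentials. They do not depend on $o$.

### 2.1. Linear theory

Let $U$ be bounded and locally Hölder, with $U\ge-2\lambda$. Let $G_U$ denote the minimal Green function of $L-U$ with respect to $m$, and also the associated operator. Let $G_U^*$ be its transpose. Put $\hat G_U(x,y)=G_U(x,y)$ if $\rho(x,y)\ge1$, and $\hat G_U(x,y)=1$ otherwise. We omit the subscript when $U=0$.

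We use the following results of Ancona [A87, A90]. See [KL] for an account with uniform constants.

- **(A1)** For $\rho=\rho(x,y)\le1$ we have $G_U(x,y)\asymp\rho^{2-d}$, or $\log(2/\rho)$ if $d=2$. The kernel $\hat G_U$, and every positive $(L-U)$-harmonic function, changes by a bounded factor when an argument moves a distance at most $1$.
- **(A2)** $\hat G(x,y)\lesssim e^{-a\rho(x,y)}\hat G_{-\lambda}(x,y)$ for some $a>0$.
- **(A3)** If $z$ is within bounded distance of a minimizing geodesic from $x$ to $y$, then $\hat G_U(x,y)\asymp\hat G_U(x,z)\hat G_U(z,y)$.
- **(A4)** For $\xi\in\partial M$, the limit $K_U(x,\xi)=\lim_{y\to\xi}G_U(x,y)/G_U(o,y)$ exists and is a minimal $(L-U)$-harmonic function. Every nonnegative $(L-U)$-harmonic function equals $K_U\nu$ for a unique finite measure $\nu$ on $\partial M$.

By uniqueness, $K_U\nu\le K_U\nu'$ if and only if $\nu\le\nu'$. We also use the resolvent identity

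$$G_U-G_{U'}=G_U(U'-U)G_{U'}=G_{U'}(U'-U)G_U\qquad(U\le U').$$

A finite Green potential $Gf$, $f\geq0$, has no positive harmonic minorant.

Let $\chi_x$ be the indicator of $B(x,1)$. By (A1), $G_U\chi_x\asymp\hat G_U(\cdot,x)$ and $G_U^*\chi_x\asymp\hat G_U(x,\cdot)$. Hence

$$\int\hat G_{-\lambda}(x,y)\hat G_{-\lambda}(y,x)\,dm(y)\asymp\langle\chi_x,G_{-\lambda}^2\chi_x\rangle\le\lambda^{-1}\langle\chi_x,G_{-2\lambda}\chi_x\rangle\lesssim1. \tag{3}$$

By (A1) the integrand is bounded, so (A2) gives

$$\hat G(x,y)\hat G(y,x)\lesssim e^{-a\rho(x,y)}. \tag{4}$$

Given $\xi\in\partial M$, let $x_0=o,x_1,x_2,\dots$ be the points at integer distance along a geodesic ray from $o$ to $\xi$. Let $B_j$ be the set of $y\in M$ whose nearest point in this sequence is $x_j$, taking the least $j$ in case of a tie. By thinness of triangles, if $y\in B_j$ then $x_j$ is within bounded distance of every geodesic from $y$ to any $x_i$. Thus (A3) gives, for $y\in B_j$,

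$$\hat G_U(x_i,y)\asymp\hat G_U(x_i,x_j)\hat G_U(x_j,y),\qquad \hat G_U(y,x_i)\asymp\hat G_U(y,x_j)\hat G_U(x_j,x_i). \tag{5}$$

Dividing the second relation by $\hat G_U(o,x_i)$ and letting $i\to\infty$ gives

$$K_U(y,\xi)\asymp\hat G_U(y,x_j)/\hat G_U(o,x_j),\qquad y\in B_j. \tag{6}$$

### 2.2. Harmonic minorants

Fix an exhaustion $(M_n)$ of $M$ by smooth relatively compact domains. By (H2), the comparison principle holds in $M_n$, both for (1) and for $L-U$ with $U\ge0$. Subharmonic functions and subsolutions are continuous and are understood in the viscosity sense.

Let $H_n^Uf$ be the $(L-U)$-harmonic function in $M_n$ with boundary values $f$. For $h\ge0$ harmonic and $U\ge0$, the sequence $H_n^Uh$ decreases to the largest $(L-U)$-harmonic minorant of $h$, which we denote by $h^U$.

- **(B1)** Let $s\ge0$ be $(L-U)$-subharmonic. If $s\le h$, then $s\le h^U$. If $s\le h-h^U$, then $s=0$. Both statements follow from $s\le H_n^Us$.
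- **(B2)** If $s\ge0$ is subharmonic with least harmonic majorant $k$, then $H_n^Us\to k^U$. Indeed, $0\le H_n^U(k-s)\le k-H_n^0s\to0$.
- **(B3)** For $V,f\ge0$, both $G_{tV}f(y)$ and $H_n^{tV}f(y)$ are log-convex in $t$, by the Feynman–Kac formula and Hölder's inequality. In particular, $h^{tV}\le h^{1-t}(h^V)^t$ for $0<t\le1$.

**Lemma 6.** *Let $V\ge0$ be bounded and locally Hölder, and put $\gamma(\xi)=K(\cdot,\xi)^V(o)\in[0,1]$. Then $(K\mu)^V=K_V(\gamma\mu)$ for every finite measure $\mu$.*

*Proof.* By Fubini's theorem and dominated convergence, we may take $\mu=\delta_\xi$. Put $f=K(\cdot,\xi)^V$ and suppose $f\ne0$.

Let $0\le f'\le f$ be $(L-V)$-harmonic. Then $f'$ is subharmonic, and its least harmonic majorant is a multiple of $K(\cdot,\xi)$. By (B2), $f'$ is the same multiple of $f$. So $f$ is minimal, and $f=\gamma(\xi)K_V(\cdot,\zeta)$ for some $\zeta$.

Let $y\to\zeta$ along a ray from $o$. By (6), $\hat G(o,y)K_V(y,\zeta)\gtrsim1$. If $\zeta\ne\xi$, then $y$ stays in finitely many of the sets $B_j$ attached to $\xi$, and (4)–(6) give $\hat G(o,y)K(y,\xi)\to0$. This contradicts $f\le K(\cdot,\xi)$. ∎

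### 2.3. Two standard nonlinear facts

In a chart $z$ centred at $x$, the function $C\alpha(x)^{-1/(p-1)}(r_0^2-|z|^2)^{-2/(p-1)}$ is a supersolution of (1), for a fixed small $r_0$ and large $C$. This gives the Keller–Osserman bound: there is a constant $\Lambda$ such that every solution satisfies

$$\alpha u^{p-1}\le\Lambda. \tag{7}$$

By Harnack's inequality, every nonzero solution is positive.

**(S)** If a subsolution $s\ge0$ lies below some supersolution, then there is a solution $v\ge s$ lying below every supersolution above $s$. It is the increasing limit of the solutions in $M_n$ with boundary values $s$. Note that nonnegative harmonic functions are supersolutions.

## 3. The linear inequality

In this section $V$ is any locally Hölder function with $0\le V\le\Lambda$. Put $\theta_0=\min(1,\lambda/\Lambda)$. For $x\in M$ and $-\theta_0\le t\le2$, define

$$g_t=G_{tV}\chi_x,\qquad g_t^*=G_{tV}^*\chi_x,\qquad q_t=g_tg_t^*,\qquad \kappa(t)=\int Vq_t\,dm,\qquad r=g_1/g_0\le1 .$$

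The function $\kappa$ is nonincreasing, and it is finite by (3).

**Lemma 7.** *For $0<\theta\le\theta_0$,*

$$\int q_0\,r^{-\theta}\big(V+\mathbf 1_{\{r<1/2\}}\big)\,dm\lesssim\kappa(2).$$

*Proof.* **Step 1: a bounded operator.** Put $S(y,z)=\big(G_{-\lambda}(y,z)G_{-\lambda}(z,y)\big)^{1/2}$. Let $f=G_{-2\lambda}\chi_x$ and $f^*=G_{-2\lambda}^*\chi_x$. The resolvent identity gives $\lambda G_{-\lambda}f\le f$ and $\lambda G^*_{-\lambda}f^*\le f^*$. By Cauchy–Schwarz, $S\sqrt{ff^*}\le\lambda^{-1}\sqrt{ff^*}$. By Schur's test, the symmetric kernel $S$ has norm at most $1/\lambda$ on $L^2(m)$.

**Step 2: approximate symmetry.** Put $J(y,z)=g_t^*(y)G_{tV}(y,z)g_t(z)$. We claim that $J(y,z)\asymp J(z,y)$.

If $\rho(y,z)\le1$, this follows from (A1). Otherwise choose a point $w$ within bounded distance of all three sides of a geodesic triangle $xyz$. By (A3),

$$J(y,z)\asymp\hat G_{tV}(x,y)\hat G_{tV}(y,z)\hat G_{tV}(z,x)\asymp\prod_{v=x,y,z}\hat G_{tV}(v,w)\hat G_{tV}(w,v),$$

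and the last expression is symmetric in $y$ and $z$. This proves the claim.

Since $tV\ge-\lambda$, it follows that

$$J(y,z)\lesssim\sqrt{J(y,z)J(z,y)}\le\sqrt{q_t(y)}\,S(y,z)\sqrt{q_t(z)}.$$

Put $R_t=G_{tV}(Vg_t)/g_t$. Integrating against $V(z)\,dm(z)$ gives $\sqrt{q_t}\,R_t\lesssim S(V\sqrt{q_t})$. By Step 1,

$$\int q_tR_t^2\,dm\lesssim\int V^2q_t\,dm\le\Lambda\kappa(t). \tag{8}$$

**Step 3: the values of $\kappa$ are comparable.** For $s<t$,

$$g_s-g_t=(t-s)G_{sV}(Vg_t)\le(t-s)G_{sV}(Vg_s),$$

and the same holds for the transposes. By Fubini, Cauchy–Schwarz and (8),

$$\kappa(s)-\kappa(t)\le2(t-s)\int Vq_sR_s\,dm\le C(t-s)\kappa(s).$$

So $\kappa(s)\le2\kappa(t)$ whenever $t-s\le1/(2C)$. Iterating gives $\kappa(-\theta_0)\lesssim\kappa(2)$.

**Step 4: conclusion.** Log-convexity at the points $-\theta,0,1$ gives $g_0r^{-\theta}\le g_{-\theta}$. Hence $q_0r^{-\theta}\le q_{-\theta}$. On $\{r<1/2\}$, the first inequality of Step 3 gives

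$$\theta R_{-\theta}\ge1-g_0/g_{-\theta}\ge1-r^\theta\ge1-2^{-\theta}\ge\theta/2 .$$

The integral in the lemma is therefore at most $\kappa(-\theta)+4\int q_{-\theta}R_{-\theta}^2\,dm$. This is $\lesssim\kappa(2)$ by (8) and Step 3. ∎

**Proposition 8.** *There are constants $\theta\in(0,p-1]$, $N\ge1$ and $C$, independent of $V$ and $o$, with the following property. For every finite measure $\nu\ne0$ on $\partial M$, the functions $h=K\nu$ and $u=K_V\nu$ satisfy*

$$\int G(o,\cdot)\,\big[Vh+(h-Nu)_+\big]\Big(\frac hu\Big)^{\theta}dm\le C\,\nu(\partial M). \tag{9}$$

*Proof.* **Reduction to a Dirac mass.** For fixed $y$, the function

$$\phi(t)=V(y)t^{1+\theta}+(t^{1+\theta}-Nt^\theta)_+$$

is convex when $0<\theta\le1$. So $(h,u)\mapsto u\,\phi(h/u)$ is convex and homogeneous of degree one. The integrand in (9) is $G(o,y)\,u\,\phi(h/u)$. By Jensen's inequality, it suffices to treat $\nu=\delta_\xi$.

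So let $h=K(\cdot,\xi)$ and $u=K_V(\cdot,\xi)$. The ball $B(o,1)$ contributes $O(1)$ to (9), by (A1). We may therefore replace $G$ by $\hat G$.

**Decomposition along the ray.** Take $x_j$ and $B_j$ as in §2.1. A superscript $j$ marks the objects of Lemma 7 centred at $x=x_j$. Put

$$b_j=r^j(o)\asymp\hat G_V(o,x_j)/\hat G(o,x_j).$$

Then $b_j\le1$, and by (A1) there is $A>0$ with $b_j\lesssim e^{A|i-j|}b_i$. Fix

$$\theta=\min\{p-1,\ \theta_0,\ a/(2A)\}.$$

By (5) and (6), there is $C_1\ge1$ such that on $B_j$

$$\hat G(o,\cdot)\,h\asymp q_0^j,\qquad h/u\le C_1b_j/r^j .$$

Take $N=2C_1$. On $B_j$, the inequality $h>Nu$ then forces $r^j<1/2$. Lemma 7 shows that the integral to be estimated is

$$\lesssim\sum_jb_j^\theta\,\kappa^j(2).$$

Put $e_i=\int_{B_i}Vq_2^i\,dm$. By (4) and (5), $q_2^j\lesssim e^{-a|i-j|}q_2^i$ on $B_i$. Hence $\kappa^j(2)\lesssim\sum_ie^{-a|i-j|}e_i$. Since $A\theta\le a/2$,

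$$\sum_jb_j^\theta\kappa^j(2)\lesssim\sum_ib_i^\theta e_i. \tag{10}$$

**Bounding the last sum.** The function $u$ is positive and satisfies $(L-(1+\theta)V)u=-\theta Vu$. By minimality of the Green function,

$$\theta\int G_{(1+\theta)V}(o,\cdot)\,Vu\,dm\le u(o)=1. \tag{11}$$

On $B_i$, relations (5) and (6) give

$$\hat G_{(1+\theta)V}(o,\cdot)\,u\asymp\frac{g^i_{1+\theta}(o)}{g^i_1(o)}\;g^{*i}_{1+\theta}\,g_1^i\ \ge\ b_i^\theta\,q_2^i .$$

Here we used monotonicity in $t$, and log-convexity in the form $g_{1+\theta}/g_1\ge(g_1/g_0)^\theta$. So (11) gives $\sum_ib_i^\theta e_i\lesssim1/\theta$. Together with (10), this proves (9). ∎

For $p=2$, the bound (11) is related to Le Gall's computation of the energy of the capacitary distribution of the Brownian snake [LG94], which suggested its use here.

## 4. Proof of Theorem 1

Let $u$ be a positive solution and put $V=\alpha u^{p-1}$. By (7) and (A4), $u=K_V\nu$ with $\nu(\partial M)=u(o)$. With $\gamma$ as in Lemma 6, we have $\Gamma:=\Gamma_u=\{\gamma=0\}$.

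Let $w$ be the supremum of the moderate solutions below $u$. This family is directed upwards, by (S) applied to $\max(v_1,v_2)$. It is also locally equicontinuous. So $w$ is the limit of an increasing sequence in the family, and is a σ-moderate solution. By (S),

$$s\le w\quad\text{for every subsolution }0\le s\le u\text{ that has a harmonic majorant.} \tag{12}$$

We prove that $w=u$.

**Step 1: $w\ge c_0u$ for a constant $c_0\in(0,1]$.** Let $h=K\nu$ and $0<\varepsilon\le1$. Put

$$f=V(\varepsilon h)^{1+\theta}u^{-\theta},\qquad s=\varepsilon h-Gf .$$

By (9), $Gf(o)\le C\varepsilon^{1+\theta}u(o)$. Thus $Gf$ is finite and $Ls=f$. For a fixed small $\varepsilon$ we get $s(o)\ge\varepsilon u(o)/2$.

We claim that $s\le u$. On $\{s>u\}$ we have $\varepsilon h>u$, so $Ls\ge V\varepsilon h\ge Vs$. Hence $(s-u)_+$ is $(L-V)$-subharmonic. By Lemma 6, $h^V=K_V(\gamma\nu)\le u$, so $(s-u)_+\le h-h^V$. The claim follows from (B1).

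On $\{s>0\}$ we now have $s\le\min(u,\varepsilon h)$. Since $\theta\le p-1$,

$$\alpha s^p=Vs\,(s/u)^{p-1}\le Vs\,(s/u)^\theta\le f=Ls.$$

So $s_+$ is a subsolution, and (12) gives $w(o)\ge\varepsilon u(o)/2$. Neither $w$ nor $\varepsilon$ depends on the base point $o$. This proves Step 1.

**Step 2: $u-w\le K_V(\mathbf 1_\Gamma\nu)$.** Put

$$\mu_n=\mathbf 1_{\{\gamma>1/n\}}\gamma^{-1}\nu,\qquad f_n=(K\mu_n)^V=K_V(\mathbf 1_{\{\gamma>1/n\}}\nu).$$

Since $f_n\le u$, we have $Lf_n=Vf_n\ge\alpha f_n^p$. By (12), $f_n\le w$. Now let $n\to\infty$.

**Step 3: $w=u$.** We adapt a convexity device of Marcus and Véron [MV98a]. Put $t=c_0/2$ and

$$\tilde w=w-t(u-w)\ \ge\ tu.$$

Since $(1+t)w=\tilde w+tu$, convexity gives

$$L\tilde w=\alpha\big((1+t)w^p-tu^p\big)\le\alpha\tilde w^p .$$

Let $v\le u$ be a moderate solution, and put $s=(v-\tilde w)_+$. On $\{s>0\}$,

$$Ls\ge\alpha(v^p-\tilde w^p)\ge\alpha\tilde w^{p-1}s\ge t^{p-1}Vs .$$

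Since $s\le v$, it has a least harmonic majorant $k=K\sigma$. Also $s\le w-\tilde w\le tK_V(\mathbf 1_\Gamma\nu)$ by Step 2. By Lemma 6 and (B2),

$$K_V(\gamma\sigma)=k^V=\lim_nH_n^Vs\le tK_V(\mathbf 1_\Gamma\nu).$$

Thus $\gamma\sigma$ is carried by $\Gamma=\{\gamma=0\}$, and so $k^V=0$. By (B1) and (B3), $s\le k^{t^{p-1}V}=0$.

Hence $v\le\tilde w$ for every such $v$. It follows that $w\le\tilde w$, which means $w=u$. So $u$ is σ-moderate.

**Step 4: the trace.** Let $v$ be a moderate solution with trace $\mu$, and put $k=K\mu$. We claim that

$$v\le u\iff k^V\le u\iff\gamma\mu\le\nu. \tag{13}$$

The second equivalence is Lemma 6. If $v\le u$, then $k^V=\lim H_n^Vv\le u$ by (B2). Conversely, if $k^V\le u$, then $(v-u)_+$ is $(L-V)$-subharmonic and lies below $k-k^V$. It vanishes by (B1).

By (13), $\mu_u\le\gamma^{-1}\nu$ off $\Gamma$. For the reverse inequality, (S) gives a solution $v_n$ with $f_n\le v_n\le\min(u,K\mu_n)$. The upper bound gives $\operatorname{tr}v_n\le\mu_n$. The lower bound, (B1) and Lemma 6 give $\gamma\mu_n\le\gamma\operatorname{tr}v_n$. So $\operatorname{tr}v_n=\mu_n$, and $\mu_u=\gamma^{-1}\nu$ off $\Gamma$.

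We have shown that, for moderate $v$, the inequality $v\le u$ is equivalent to $\operatorname{tr}v\le\mu_u$ off $\Gamma_u$. By Step 3,

$$u=\sup\{v:\ v\text{ is moderate and }\operatorname{tr}v\le\mu_u\text{ off }\Gamma_u\}.$$

Hence ordered traces give ordered solutions.

Conversely, suppose $u_1\le u_2$. The potentials are then ordered, so $\Gamma_{u_1}\subset\Gamma_{u_2}$. Every moderate $v\le u_1$ satisfies $\operatorname{tr}v\le\mu_{u_2}$ off $\Gamma_{u_2}$. Therefore $\mu_{u_1}\le\mu_{u_2}$ there. ∎

## 5. Removable sets

### 5.1. Proof of Theorem 2

**From a measure to a solution.** Let $\nu\ne0$ be carried by $F$, with $\mathcal E_o(\nu)<\infty$. Put

$$h=K\nu,\qquad P=G\big(\min\{\alpha h^p,h\}\big).$$

If $\alpha h^{p-1}\ge1$ at $x$, then $\min\{\alpha h^p,h\}\gtrsim h(x)$ on $B(x,1)$, by (A1) and (H4). So there is a constant $C_*\ge1$, independent of $\nu$ and $o$, such that

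$$h(x)>C_*P(x)\ \Longrightarrow\ \alpha(x)h(x)^{p-1}<1. \tag{14}$$

Put $s=(h-C_*P)_+$. Where $s>0$, we have $Ls=C_*\alpha h^p\ge\alpha s^p$. Also $s\not\equiv0$, because $P$ has no positive harmonic minorant. By (S), there is a positive solution $v$ with $s\le v\le h$.

Let $\zeta\in\partial M\setminus F$. For $y$ near $\zeta$ and $\xi\in F$, the index $j$ in (6) is uniformly bounded, since it differs from the Gromov product $(y|\xi)_o$ by $O(1)$. Hence $h=O(G(\cdot,o))$ near $\zeta$, and $v$ vanishes off $F$.

Moreover $v(o)\ge\nu(F)-C_*\mathcal E_o(\nu)$. This gives the lower bound for $U_F(o)$, with $\varepsilon_0=1/(2C_*)$.

**From a solution to a measure.** Let $u=K_V\nu$ be a positive solution vanishing off $F$, where $V=\alpha u^{p-1}$.

Each $\zeta\in\partial M\setminus F$ has an open neighbourhood $O$ in $M\cup\partial M$ with $\int_{O\cap M}\hat G(o,\cdot)\,u\,dm<\infty$, by (3). On the other hand, for $\xi\in O\cap\partial M$, (6) gives $\hat G(o,\cdot)K_V(\cdot,\xi)\gtrsim1$ on every ball $B(x_j,1)$. The integral of this function over $O\cap M$ is therefore infinite. By Fubini, $\nu(O\cap\partial M)=0$. So $\nu$ is carried by $F$, and $\nu(F)=u(o)$.

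Let $h=K\nu$ and $0<\varepsilon\le1$. Where $\varepsilon h\le2Nu$,

$$\alpha(\varepsilon h)^p=V\varepsilon h\,(\varepsilon h/u)^{p-1}\lesssim\varepsilon^{1+\theta}Vh\,(h/u)^\theta .$$

Where $\varepsilon h>2Nu$,

$$\varepsilon h\le2\varepsilon^{1+\theta}(h-Nu)_+(h/u)^\theta.$$

Proposition 8 now gives $\mathcal E_o(\varepsilon\nu)\lesssim\varepsilon^{1+\theta}\nu(F)$. For a fixed small $\varepsilon$, the measure $\varepsilon\nu$ is admissible in the supremum, and it has mass $\varepsilon u(o)$. ∎

### 5.2. Proof of Theorem 3

Constants may now depend on $D$ and $o$. The Gromov boundary is $\partial D$ [BHK].

The two notions of vanishing off $F$ agree. In one direction, $G_D(\cdot,o)$ tends to $0$ on $\partial D$. In the other, a solution that tends to $0$ on a boundary ball lies locally below a harmonic function that does so, and the boundary Harnack principle applies.

Since

$$\mathcal E_o(\nu)=\int_DG_D(o,y)\min\{(K\nu)^p,\delta^{-2}K\nu\}\,dy,$$

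Theorem 2 shows that statement 2 implies statement 1.

We use the following standard estimates [JK].

- $\omega$ is doubling.
- Away from $o$, $G_D(o,y)\asymp\delta(y)^{2-d}\omega(B(\xi,\delta(y)))$ whenever $\xi\in\partial D$ and $|y-\xi|\lesssim\delta(y)$. The lower bound also holds near $o$.
- $K(y,\xi)\lesssim1/\omega(B(\xi,|y-\xi|))$, and the two sides are comparable when $|y-\xi|\lesssim\delta(y)$.

For $k\ge0$ put

$$r_k=2^{1-k}\operatorname{diam}D,\qquad\Theta_k(\zeta)=\frac{\nu(B(\zeta,r_k))}{\omega(B(\zeta,r_k))},\qquad W\nu=\sum_{k\ge0}r_k^2\,\Theta_k^{p-1}.$$

By doubling, the condition in statement 3 is equivalent to $\int W\nu\,d\nu<\infty$. By Fubini, for $f\ge0$,

$$\int\Theta_kf\,d\omega=\int\nu(d\xi)\int_{B(\xi,r_k)}\frac{f(\zeta)}{\omega(B(\zeta,r_k))}\,\omega(d\zeta). \tag{15}$$

Also $\Theta_k(\zeta)\gtrsim\Theta_{k+1}(\xi)$ if $|\zeta-\xi|<r_{k+1}$, and $\Theta_k(\zeta)\lesssim\Theta_{k-1}(\xi)$ if $|\zeta-\xi|<r_k$. Here $\Theta_{-1}=\Theta_0$.

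**1 implies 3.** By Theorem 2, $F$ carries $\nu\ne0$ with $\mathcal E_o(\nu)<\infty$. For $\zeta\in\partial D$, the set $\{y\in D:|y-\zeta|<r_k,\ \delta(y)>cr_k\}$ has volume $\gtrsim r_k^d$, by the corkscrew condition. On this set $K\nu\gtrsim\Theta_k(\zeta)$. Each $y$ occurs for boundedly many $k$. The Green function estimate, Fubini and (15) give

$$\mathcal E_o(\nu)\gtrsim\sum_k\int\Theta_k\min\{r_k^2\Theta_k^{p-1},1\}\,d\omega\gtrsim\int\sum_{k\ge1}\min\{r_k^2\Theta_k^{p-1},1\}\,d\nu .$$

So $W\nu<\infty$ $\nu$-almost everywhere. For large $n$, the restriction of $\nu$ to $\{W\nu\le n\}$ is nonzero and satisfies statement 3.

**3 implies 2.** Suppose $\delta(y)\asymp r_k$ and $|y-\zeta|\lesssim r_k$. The bound on $K$ gives $K\nu(y)\lesssim\sum_{i\le k}\Theta_i(\zeta)$. By Hölder's inequality,

$$K\nu(y)^p\lesssim\sum_{i\le k}2^{k-i}\Theta_i(\zeta)^p.$$

A small ball around $o$ contributes a finite amount to the integral in statement 2. By the Green function estimate, Fubini and (15), the rest is

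$$\lesssim\sum_kr_k^2\sum_{i\le k}2^{k-i}\int\Theta_i^p\,d\omega\lesssim\sum_ir_i^2\int\Theta_i^p\,d\omega\lesssim\int W\nu\,d\nu<\infty .\qquad∎$$

## 6. Proof of Theorem 4

By [EP99], stated as Theorem EP1 in [P], the compact support property fails if and only if (2) has a nonzero nonnegative solution in $D\times(0,\infty)$ with zero initial data.

We have $G(o,y)\,dm=\mathcal G(o,y)\tau^{-1}dy$. So the integral in Theorem 4 is $\mathcal E_o(\nu)$ for the weight $\tau\alpha$, where $h=K\nu$.

**Necessity.** Let $u$ solve (2) with zero initial data, and suppose $u(\cdot,T)\not\equiv0$. Let $v_n$ solve $Lv=\tau\alpha v^p$ in $M_n$, with constant boundary value $\max_{\partial M_n\times[0,T]}u$. By parabolic comparison, $v_n\ge u(\cdot,T)$. The Keller–Osserman bound is local, so a subsequence converges to a positive solution on $D$. Theorem 2 with $F=\partial M$ supplies $h$.

**Sufficiency.** Let $h=K\nu>0$ with $\mathcal E_o(\nu)<\infty$. Restrict $\nu$ to a set of positive measure on which the mean lifetimes are bounded. Then $Q=G(\tau h)$ is finite, and $(\mathcal A+\beta)Q=-h$.

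Take $P$ and $C_*$ as in §5.1, for the weight $\tau\alpha$, and put

$$s(x,t)=\big(\min(t,1)\,h(x)-C_*P(x)-Q(x)\big)_+ .$$

Where $s>0$, (14) applies and gives

$$(\mathcal A+\beta)s-s_t\ge C_*\alpha h^p+h-h\ge\alpha s^p .$$

So $s$ is a subsolution of (2) with $s(\cdot,0)=0$. Also $s(\cdot,1)\not\equiv0$, because $C_*P+Q$ is a Green potential.

The solutions of (2) in $M_n\times(0,\infty)$ with parabolic boundary values $s$ increase with $n$ and lie between $s$ and $h$. Extend them by $0$ to $t<0$. Interior estimates show that their limit is a nonzero solution with zero initial data.

**The lifetime condition.** Suppose $\tau\le Ce^{-c\rho(o,\cdot)}$. On $B_j$ we have $\rho(o,\cdot)\ge j/2$. By (3), (5) and (6),

$$\int\hat G(o,\cdot)K(\cdot,\xi)\,\tau\,dm\lesssim\sum_je^{-cj/2}<\infty .\qquad∎$$

## 7. Proof of Theorem 5

The domain consists of two channels leading to $0$, which repeatedly merge. The narrow channel supports a solution. The wide channel is entered through tiny gates. It forces positive harmonic functions to grow slowly, while the Keller–Osserman bound makes the gates negligible for solutions.

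**The domain.** Write $x=e^{-t+i\varphi}$. The equation becomes

$$\Delta_{t,\varphi}u=e^{-2t}u^p.$$

Let $t_1=10$ and $t_{n+1}=t_n+\ell_n$. The lengths $\ell_n\ge20$ and the widths $\eta_n\in(0,1)$ are chosen below. Let $D$ be the half-strip $\Sigma=(0,\infty)\times(0,2\pi)$ with the following sets removed:

$$[t_n+1,\,t_{n+1}-1]\times\{2\pi/3\}\quad\text{and}\quad\{t_n+1\}\times[2\pi/3,\,2\pi-\eta_n],\qquad n\ge1 .$$

The $n$-th *gate* is $I_n=\{t_n+1\}\times(2\pi-\eta_n,2\pi)$. Put $o=(1,\pi)$ and $y_n=(t_n,\pi)$.

In the $x$-plane, the complement of $D$ contains $[0,\infty)$. Each of its points $x\neq0$ lies in a continuum in the complement of diameter at least $c|x|$. So the complement satisfies the capacity density condition. Hence $D$ is regular and satisfies Hardy's inequality [A86].

A solution vanishing on the boundary extends by $0$ to a subsolution in the $(t,\varphi)$-plane. The Keller–Osserman bound in unit discs therefore gives

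$$u(t,\varphi)\le Ce^{2t/(p-1)}, \tag{16}$$

with $C$ depending only on $p$.

**A positive solution exists.** Let $f''=(\tfrac94+e^{-t/2})f$ with $f(0)=0$ and $f'(0)>0$. Since $e^{-t/2}$ is integrable, we can take $f'(0)$ so small that $f\le e^{3t/2}$.

Put $u_0=f(t)\sin(3\varphi/2)$ for $0<\varphi<2\pi/3$, and $u_0=0$ elsewhere. Since $p\le2$, where $u_0>0$ we have

$$\Delta u_0=e^{-t/2}u_0\ge e^{-2t}u_0^p.$$

So $u_0$ is a subsolution vanishing on $\partial D\setminus\{0\}$.

The solutions in $D\cap\{t<t_n\}$ with boundary values $u_0$ increase with $n$, and they satisfy (16) for $t\le t_n-1$. Their limit is a positive solution. It vanishes continuously on $\partial D\setminus\{0\}$, because the approximations are subharmonic and locally uniformly bounded, and the boundary is regular.

**No such solution is moderate.** Let $v$ be a solution vanishing on $\partial D\setminus\{0\}$, and suppose $v\le h$ with $h>0$ harmonic.

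First we bound $h$. For $t_n+4\le t\le t_{n+1}-4$, the disc of radius $2\pi/3$ centred at $(t,4\pi/3)$ lies in $D$. Harnack's inequality gives $|\nabla\log h|\le3/\pi<1$ at its centre. Joining $o$ to $(t_n+4,4\pi/3)$ by a Harnack chain through the gate, we obtain

$$h(y_{n+1})\le C_ne^{\ell_n}h(o),$$

where $C_n$ depends only on $t_1,\dots,t_n$ and $\eta_1,\dots,\eta_n$.

The rectangle $\{|t-t_{n+1}|<1\}\cap\Sigma$ lies in $D$. By the Poisson representation there, the integral of $h$ over $\{|t-t_{n+1}|<1/2\}\cap\Sigma$ is at most $Ch(y_{n+1})$. The mean value inequality for the zero extension of $v$ then gives

$$\sup_{t=t_{n+1}}v\le CC_ne^{\ell_n}h(o). \tag{17}$$

Run Brownian motion from $o$ until it hits $\partial D\cup I_n\cup\{t=t_{n+1}\}$. It stops on $I_n$ with probability at most $\pi_n$, the probability of hitting $I_n$ before leaving $\Sigma$. For fixed $t_n$, we have $\pi_n\to0$ as $\eta_n\to0$.

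To stop on $\{t=t_{n+1}\}$, the path must cross the lower channel, which has width $2\pi/3$ and length $\ell_n-2$. Consider an attempt that starts in this channel on $\{t=t_n+2\}$ and runs until it leaves the channel. It succeeds with probability at most $Ce^{-3\ell_n/2}$, and it is absorbed on the walls with probability at least $c>0$. Summing over attempts, the path stops on $\{t=t_{n+1}\}$ with probability at most $Ce^{-3\ell_n/2}$.

Since $v$ is subharmonic, (16) and (17) give

$$v(o)\le C\,e^{2t_n/(p-1)}\pi_n+C\,C_ne^{-\ell_n/2}h(o).$$

We now choose the parameters inductively, independently of $v$ and $h$. Given $t_n$, choose $\eta_n$ with $e^{2t_n/(p-1)}\pi_n\le1/n$. Then choose $\ell_n$ with $C_ne^{-\ell_n/2}\le1/n$. Letting $n\to\infty$ gives $v(o)=0$, so $v\equiv0$.

Thus the positive solution constructed above dominates no nonzero moderate solution. ∎
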